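\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bf Complex bounds for invariant circles of analytic twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Denjoy inequality for the rational invariant circles of analytic
area-preserving twist maps, with a constant that depends only on a width of
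analyticity. It follows that, for a residual set of rotation numbers, every
invariant circle of every such map is $C^1$ and minimal, and that the standard
map has no rational invariant circle at any non-zero value of its parameter.
We also show that the KAM circles of the standard map have natural boundaries,
whose distance to the real axis tends to zero at breakup.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A priori bounds are obtained for invariant circles of analytic area-preserving
twist maps, without assuming that the map is close to integrable. These circles
are the cross sections of the invariant tori of Hamiltonian systems with two
degrees of freedom, and the flow on such a torus is of Poincar\'e type. For
analytic vector fields on $\Tt^2$ near a constant one, Lopes Dias \cite{jld}
proved under a diophantine condition that renormalisation along the continued
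fraction expansion converges, and he pointed to Hamiltonian systems and the
breakup of their tori. Far from integrability, however, a torus is only known
to be Lipschitz. The distortion estimates behind the global theory of flows on
$\Tt^2$ are then missing, beginning with Denjoy's.

The renormalisation picture of the breakup is due to MacKay \cite{MacKay}, and
Koch \cite{Koch} proved that a critical fixed point exists. Little has been
proved about the circles of a given map at arbitrary parameter values. We
consider three old questions. The first, going back to Herman and Mather, is
whether an irrational invariant circle of an analytic map has to be $C^1$ and
minimal \cite{Herman,MY,FK}. The second is whether the standard map can have a
rational invariant circle; a circle of periodic points would be a missing step
in the devil's staircase of the Frenkel--Kontorova model \cite{Aubry}. The
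third is whether its KAM circles have the natural boundaries found numerically
by Greene and Percival \cite{GP,Percival}.

We settle here the second and third questions, for the standard map and for
every other non-constant entire potential. The first is answered affirmatively
for a residual set of Liouville rotation numbers, the same for all maps. It
remains open for the other rotation numbers, including the diophantine ones.

All the proofs start from one observation. The conjugate of a complex orbit is
again an orbit, so the imaginary part of an orbit obeys a discrete maximum
principle, like the difference of two real orbits in Aubry's crossing lemma
\cite{Aubry}. Hence a monotone family of real orbits, when continued
analytically, preserves the upper half-plane. Functions with this property are a
classical source of complex bounds in one-dimensional renormalisation, going
back to Epstein and Lascoux \cite{EL}. There they arise as inverse branches of
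polynomials, whereas here the property comes from the twist condition.

\medskip

Section \ref{circles} recalls what we need about twist maps. In Section
\ref{complex} we introduce complex orbits and state a proposition on stable
curves, which is proved in Section \ref{stable}. The main theorems are
presented in Section \ref{results}, together with their consequences and the
earlier work on each. Their proofs occupy Sections \ref{distortion} to
\ref{entire}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Twist Maps and their Invariant Circles}\label{circles}

Let $H(x,x')$ be real analytic on an open subset of $\Rr^2$, the set and the
function being invariant under $(x,x')\mapsto(x+1,x'+1)$, and assume that
$b=-\partial_1\partial_2H>0$. The corresponding {\it analytic twist map} is
$(x,-\partial_1H(x,x'))\mapsto(x',\partial_2H(x,x'))$. We identify its orbits
with the sequences that verify
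\begin{equation}\label{EL}
\partial_2H(x_{k-1},x_k)+\partial_1H(x_k,x_{k+1})=0,\qquad k\in\Zz.
\end{equation}
The main example is $H=\frac12(x'-x)^2+V(x)$ with a $1$-periodic potential $V$.
Writing $\varphi=V'$, we get
\begin{equation}\label{standard}
x_{k+1}-2x_k+x_{k-1}=\varphi(x_k).
\end{equation}
The {\it standard map} is the case $\varphi(x)=\frac K{2\pi}\sin2\pi x$.

An {\it invariant circle} is an increasing homeomorphism $g$ of $\Rr$, with
$g(x+1)=g(x)+1$, such that $(g^k(x))_{k\in\Zz}$ is an orbit for every $x$. It
represents the invariant curve $y=-\partial_1H(x,g(x))$. By Birkhoff's theorem,
all the homotopically non-trivial invariant simple closed curves of a twist map
of the cylinder are of this form \cite{Herman}. Subtracting (\ref{EL}) for two
close orbits of $g$ shows that $g$ and $g^{-1}$ are Lipschitz. The circle is
called rational or irrational according to its rotation number
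$\lim g^k(x)/k$. If this number is $p/q$, always in lowest terms, the periodic
points are the fixed points of $g^q-p$. They need not fill the circle.

A {\it Jacobi field} along an orbit is a solution of the linearisation of
(\ref{EL}), which has the form
$$
b_k\xi_{k+1}+b_{k-1}\xi_{k-1}=a_k\xi_k,\qquad b_k=b(x_k,x_{k+1}).
$$
A non-negative Jacobi field that vanishes at one index vanishes at the two
adjacent ones, and so everywhere.

\begin{lemma}\label{jacobi}
Along any orbit of an invariant circle:
\begin{enumerate}
\item[(i)] there is a positive Jacobi field;
\item[(ii)] a non-zero Jacobi field that vanishes at an index has a strict
constant sign on each side of it;
\item[(iii)] if a positive Jacobi field is bounded along a sequence
$k\to+\infty$ and along a sequence $k\to-\infty$, then all the positive Jacobi
fields are proportional to it.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) take a limit of $(g^k(y)-g^k(y'))/(y-y')$ along a sequence
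$y,y'\to x_0$. If $\xi$ is a positive Jacobi field and $\eta$ is any other,
then
$$
\frac{\eta_{k+1}}{\xi_{k+1}}-\frac{\eta_k}{\xi_k}=\frac c{b_k\xi_k\xi_{k+1}}
$$
with a constant $c$. This gives (ii). The coefficients $a_k$, $b_k$ and $1/b_k$
are bounded, hence so is $\xi_{k+1}/\xi_k$. In the situation of (iii) the
right-hand side is therefore summable at neither end, unless $c=0$. So $\eta>0$
forces $c=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Complex Orbits and Typically Real Functions}\label{complex}

Near the graph of an invariant circle $g$, equation (\ref{EL}) can be solved as
\begin{equation}\label{rec}
x_{k+1}=G(x_{k-1},x_k),
\end{equation}
where $G$ is real analytic and $\partial_1G=-b_{k-1}/b_k<0$.

\begin{definition}
The map has {\it width} $r>0$ along $g$ if $G$ extends holomorphically to
$$
\NN_r(g)=\{(x+u,g(x)+v)\in\Cc^2\colon x\in\Rr,\ |u|<r,\ |v|<r\}
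$$
with $\re\partial_1G<0$.
\end{definition}

Every analytic twist map has some positive width along each of its invariant
circles. For (\ref{standard}) we have $\partial_1G=-1$, so that any $r$ is
allowed when $\varphi$ is entire.

\begin{lemma}\label{sturm}
Let $(x_k)_{k\in\Zz}$ solve (\ref{rec}), with every $(x_{k-1},x_k)$ in
$\NN_r(g)$. If $\im x_k\geq0$ for all $k$, then these numbers are all positive
or all zero. If the $x_k$ are real, the same alternative holds for a
non-negative solution of the linearisation of (\ref{rec}).
\end{lemma}

\begin{proof}
If $x_k$ is real, then
$$
\im x_{k+1}=\im x_{k-1}\int_0^1
\re\partial_1G(\re x_{k-1}+it\im x_{k-1},x_k)\,dt.
$$
The integral is negative, so $x_{k\pm1}$ are real too. Likewise, $\xi_k=0$ gives
$\xi_{k+1}=\partial_1G\cdot\xi_{k-1}$, and so $\xi_{k\pm1}=0$.
\end{proof}

We call a holomorphic function $f$ on a disc centred at zero {\it typically
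real} if $f(0)=0$, $f'(0)>0$ and $\im f(\zeta)\im\zeta\geq0$. The last condition
follows from the first two when $f$ is univalent and real on the real axis. Let
$\Dd$ be the unit disc, $m$ the normalised Lebesgue measure on its boundary, and
$E=\{\zeta\in\partial\Dd\colon|1-\zeta^2|\geq1\}$. Note that $m(E)=2/3$.

\begin{lemma}\label{typical}
A typically real function $f$ on $\Dd$ satisfies
\begin{equation}\label{growth}
|f''(0)|\leq4f'(0),\qquad
|f(\zeta)|\leq\frac{f'(0)|\zeta|}{(1-|\zeta|)^2},\qquad
f(t)\geq\frac{f'(0)\,t}{(1+t)^2}\quad(0<t<1).
\end{equation}
It has finite radial limits almost everywhere, and for $r>0$
\begin{equation}\label{weak}
m\{\zeta\in E\colon|f(\zeta)|\geq r\}\leq2f'(0)/r.
\end{equation}
\end{lemma}

\begin{proof}
By Rogosinski's theorem \cite[\S2.8]{Duren},
$f(\zeta)=f'(0)\,\zeta\,P(\zeta)/(1-\zeta^2)$ with $\re P>0$ and $P(0)=1$.
Schwarz's lemma gives $|P'(0)|\leq2$ and
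$|P(\zeta)|^{\pm1}\leq(1+|\zeta|)/(1-|\zeta|)$, whence (\ref{growth}). The
radial limits exist by Fatou's theorem. For $t>0$, the bounded positive harmonic
function $\re(P/(P+t))$ has mean $1/(1+t)$ and is at least $1/2$ where
$|P|\geq t$. So $m\{|P|\geq t\}\leq2/t$, which is Kolmogorov's inequality. Now
take $t=r/f'(0)$.
\end{proof}

A non-periodic orbit of a rational circle tends to a periodic one in each
direction of time. The latter may be hyperbolic or parabolic, and the following
statement covers both cases.

\begin{proposition}\label{curves}
Let $z_k=g^k(z_0)$ be a non-periodic orbit of a rational invariant circle. For
each sign there are real analytic functions $x_k^\pm(w)$, $k\in\Zz$, on a common
interval around zero, such that:
\begin{enumerate}
\item[(i)] $x_k^\pm=g^k\circ x_0^\pm$, $x_k^\pm(0)=z_k$ and
$\xi_k^\pm:=(x_k^\pm)'(0)>0$;
\item[(ii)] as $k\to\pm\infty$, the $x_k^\pm$ extend holomorphically to discs
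centred at zero whose radii tend to infinity, $\xi_k^\pm\to0$, and
$(x_k^\pm(w)-z_k)/\xi_k^\pm\to w$ uniformly on compact subsets of $\Cc$.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{stable}. By (i), $g$ is analytic at its
non-periodic points. By (ii), on any fixed disc $|w|<T$ and for $\pm k$ large
enough, the functions $x_k^\pm-z_k$ are univalent, typically real and as small
as we wish. The $x_k^\pm$ then solve (\ref{rec}) on that disc, by analytic
continuation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Denjoy Inequality and the Breakup of Circles}\label{results}

\begin{theorem}\label{denjoy}
Let $g$ be an invariant circle with rotation number $p/q$ of an analytic twist
map which has width $r$ along $g$. Then, at every non-periodic point,
$$
|\log Dg^q|\leq\frac{24}r.
$$
\end{theorem}

The bound does not involve $q$. Some dependence on $r$ is needed, as one sees
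from an example in Suris' integrable family \cite{Suris}. If $\phi_t$ is the
flow of $\dot x=\sin\pi x$, then $\varphi(x)=\phi_t(x)+\phi_{-t}(x)-2x$ is
analytic and $1$-periodic. The map (\ref{standard}) has an invariant circle
equal to $\phi_t$ on $[0,1]$, and its slopes at the origin are $e^{\pm\pi t}$.

Given $L\colon\Nn\to\Nn$, denote by $\LL$ the set of irrational numbers whose
convergents $p_n/q_n$ verify $q_{n+1}\geq L(q_n)$ for infinitely many $n$. This
set is residual in $\Rr$, whatever $L$ is.

\begin{theorem}\label{regular}
There is a function $L$ with the following property. If an invariant circle of
any analytic twist map has its rotation number in $\LL$, then it is of class
$C^1$ and is topologically conjugate to a rotation.
\end{theorem}

Herman \cite{Herman} constructed Denjoy counterexamples on invariant circles of
maps of class $C^{3-\varepsilon}$. Non-differentiable irrational circles were
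found by Arnaud \cite{Arnaud2} for $C^2$ maps, by Avila and Fayad \cite{AF} for
$C^1$ maps with minimal dynamics on the circle, and recently by Wang
\cite{Wang} for $C^\infty$ maps. The analytic case is asked for in
\cite[Problem 3.1.1]{MY} and \cite[Question 26]{FK}, and is listed as open in
\cite{Wang}. Theorem \ref{regular} shows that an analytic example cannot be
produced by a scheme that allows arbitrarily fast rational approximations. One
may compare with circle homeomorphisms having critical points, for which
Denjoy's theorem fails in $C^\infty$ \cite{Hall} and holds in the analytic class
\cite{Yoccoz}. Our function $L$ comes from a compactness argument and is not
explicit.

As $H$ only has to be defined near the circle, the theorem applies to flows.
Take an analytic Hamiltonian in $(x,y,t)\in\Tt\times\Rr\times\Tt$ with positive
second derivative in $y$, and an invariant torus that is a Lipschitz graph over
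$(x,t)$. Difference quotients of orbits on the torus give solutions of the
variational equation with $\delta x>0$. By Sturm's separation theorem there are
no conjugate points, so the time-one map is a twist map near the circle $t=0$.
If the winding ratio has its slope in $\LL$, the torus is therefore $C^1$ and
its flow is topologically equivalent to a constant one.

\begin{theorem}\label{norational}
If $\varphi\neq0$ is entire, then (\ref{standard}) has no rational invariant
circle. Moreover, $L$ can be chosen so that for no trigonometric polynomial
$\varphi\neq0$ is there an invariant circle with rotation number in $\LL$.
\end{theorem}

In particular, this holds for the standard map at every $K\neq0$. It was known
from the work of Arnaud, Massetti and Sorrentino \cite{AMS} that, for a given
$p/q$, a circle of periodic points can exist only for finitely many $K$.
Connections between hyperbolic saddles of entire maps are excluded by a theorem
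of Ushiki \cite{Ushiki}, which we do not use.

Mather \cite{Mather} proved that the minimal average action is differentiable at
$p/q$ only if there is an invariant circle of periodic points with that
rotation number. So, for a non-constant entire potential it has a corner at
every rational. That is, every commensurate phase of the Frenkel--Kontorova
chain is locked, at every non-zero coupling. Another consequence is that no
annulus is foliated by invariant circles, since their rotation numbers would
fill an interval.

\medskip

We turn to KAM circles. For an irrational $\alpha$, a {\it hull function} is an
analytic diffeomorphism
$h(\theta)=\theta+\sum_{n\in\Zz}\hat h_ne^{2\pi in\theta}$ of $\Rr$ such that
\begin{equation}\label{hull}
h(\theta+\alpha)-2h(\theta)+h(\theta-\alpha)=\varphi(h(\theta)).
\end{equation}
It is unique up to translations of $\theta$. Indeed, if one hull function is
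translated until it touches another from above, then (\ref{hull}) makes them
agree on a dense set. Let $|\im\theta|<\sigma$ be the largest strip on which $h$
is holomorphic, and put $\sigma=0$ if there is no hull function.

\begin{theorem}\label{boundary}
Let $\varphi\neq0$ be entire and $\alpha$ irrational.
\begin{enumerate}
\item[(i)] A hull function has $\sigma<\infty$, and $\im h>0$ on
$0<\im\theta<\sigma$. For $n\neq0$ and real $\theta$,
$$
|\hat h_n|\leq\frac\sigma{\sinh(2\pi|n|\sigma)},\qquad
\left|\frac{h''(\theta)}{h'(\theta)}\right|\leq\frac\pi\sigma.
$$
\item[(ii)] The lines $\im\theta=\pm\sigma$ are natural boundaries of $h$.
\item[(iii)] For the family $K\varphi$, the width $\sigma(K)$ is upper
semicontinuous in $K$. If $\alpha$ is diophantine, then $\sigma(K)\to0$ as $K$
tends to any boundary point of the set $\{K\colon\sigma(K)>0\}$.
\end{enumerate}
\end{theorem}

Part (ii) is the natural boundary of \cite{GP,Percival}. Calleja and de la Llave
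\cite{CL} showed that Sobolev norms of $h$ blow up at breakup, which leaves room
for a blow-up inside a strip of fixed width. Part (iii) rules this out. Finally,
for $g(x)=h(h^{-1}(x)+\alpha)$ the second bound in (i) yields
$$
|\log Dg^{q_n}|\leq\frac\pi\sigma\,|q_n\alpha-p_n|.
$$
The renormalisations of the circle map thus approach rotations geometrically,
as the vector fields of \cite{jld} approach constant ones, with a constant that
depends only on $\sigma$ all the way up to breakup.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stable Curves of a Periodic Orbit}\label{stable}

We prove Proposition \ref{curves} for the sign $+$. The other case follows by
reversing time, which replaces $H(x,x')$ by $H(x',x)$ and $g$ by $g^{-1}$. It is
enough to construct $x_k^+$ for large $k$. The remaining ones are obtained by
solving (\ref{EL}) backwards along the circle, and their derivatives are
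positive because $g$ is Lipschitz. Stable curves of parabolic points are well
studied (see \cite{Fontich}), but we need the precise form (ii).

The sequence $z_{jq}-jp$ converges monotonically to a periodic point $c_0$,
whose orbit we call $(c_k)$. By Lemma \ref{jacobi}(ii) and the implicit function
theorem, the orbit segments close to $(c_0,\dots,c_q)$ are analytic functions of
their endpoints:
$$
x_i=c_i+\chi_i(x_0-c_0,x_q-c_q),\qquad0\leq i\leq q.
$$
By the same lemma, the two partial derivatives of $\chi_i$ at the origin are
non-negative and not both zero, and $\partial_2\chi_1>0$. The sum of $H$ along
the segment is an analytic function $\hat H$ of $(x_0-c_0,x_q-c_q)$, with
$\partial_1\partial_2\hat H=-b_0\partial_2\chi_1<0$. Orbits that stay close to
$(c_k)$ correspond to the small solutions of (\ref{EL}) for $\hat H$.

Let $y_j=z_{jq}-c_{jq}$. We will construct solutions $y_j+e_j(w)$ of this
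reduced equation such that $e_j(0)=0$ and $e_j(w)/\varepsilon_j\to w$ on compact
sets. Here $\varepsilon_j>0$, $\varepsilon_j\to0$ and
$\varepsilon_{j+1}/\varepsilon_j\to\lambda\in(0,1]$. The corresponding orbits
then verify
$$
x^+_{jq+i}(w)-z_{jq+i}=\varepsilon_j\,
(\partial_1\chi_i+\lambda\partial_2\chi_i)(0,0)\,(w+o(1)),
$$
which is (ii). We will also check that the orbits of $g$ near $(z_k)$ belong to
the family, with $w$ real and bounded. As $e_j$ is univalent on a large disc for
large $j$, they account for all small real $w$, which is (i).

The linearisation of the reduced equation at zero is
\begin{equation}\label{trace}
\eta_{j+1}+\eta_{j-1}=\tau\eta_j.
\end{equation}
It has a positive solution on $\Zz$ by Lemma \ref{jacobi}(i), so $\tau\geq2$.

Suppose that $\tau=\lambda+\lambda^{-1}$ with $0<\lambda<1$. The local stable
manifold is analytic and the dynamics on it is analytically linearisable. So the
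solutions tending to zero are, for large $j$, the sequences $S(\lambda^ju)$,
where $S(u)=u+O(u^2)$ is real analytic. If $y_j=S(\lambda^ju_0)$, we take
$e_j(w)=S(\lambda^j(u_0+w))-y_j$ and $\varepsilon_j=\lambda^j$. The nearby
orbits of $g$ converge uniformly to $(c_k)$, so they are in this family.

\subsection{The Parabolic Case}

Let $\tau=2$. Changing the signs of $y$ and $w$ if necessary, we assume that
$y_j$ decreases to zero. Write $\nabla y_j=y_j-y_{j-1}$, and similarly for other
sequences, and put $d_j=\nabla y_j<0$. Let $A(y)$ be the derivative of
$\hat H(y,y)$, so that $A(0)=A'(0)=0$. For three consecutive terms $y-d$, $y$,
$y+d'$ the reduced equation reads
$$
A(y)+\partial_1\partial_2\hat H(y,y)\,(d'-d)+O(d^2+d'^2)=0.
$$
Solving for $d'$, with $A(y)$ treated as an independent variable, we find
$$
d_{j+1}-d_j=Q(y_j,d_j),\qquad Q(y,d)=A(y)Q_1(y,d)+d^2Q_2(y,d),
$$
where $Q_1,Q_2$ are analytic and $Q_1(0,0)>0$.

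We first determine the size of $y_j$. The ratios $t_j=y_{j+1}/y_j<1$ are bounded
away from zero, as $g^{-1}$ is Lipschitz, and $t_j+1/t_{j-1}\to2$. Their lower
limit $t$ thus satisfies $t+1/t\leq2$, so $t_j\to1$. Multiplying the equation by
$d_j+d_{j+1}$ and summing,
$$
d_j^2=\sum_{i\geq j}(y_{i-1}-y_{i+1})A(y_i)Q_1(y_i,d_i)
+O\Big(y_j\max_{i\geq j}d_i^2\Big).
$$
This is impossible if $A\equiv0$. So $A$ vanishes to a finite order $n\geq2$,
and $d_j^2/y_j^{n+1}$ has a positive limit. The increments of $y_j^{-(n-1)/2}$
then have a positive limit as well. With $\beta=2/(n-1)$ we obtain
$$
y_j\asymp j^{-\beta},\qquad|d_j|\asymp j^{-1-\beta},\qquad
\nabla d_j=O(j^{-2-\beta}).
$$
Hence, for complex $y,d$ with $y-y_j=O(|d_j|)$ and $d=O(|d_j|)$,
\begin{equation}\label{Qbounds}
\begin{gathered}
Q_y=O(j^{-2}),\qquad Q_d=O(j^{-1-\beta}),\\
Q_{yy}=O(j^{\beta-2}),\qquad Q_{yd}=O(j^{-1}),\qquad Q_{dd}=O(1).
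\end{gathered}
\end{equation}

We look for solutions $y_j+e_j$ with $e_j=d_ju_j$, where $u_j$ and
$v_j=j\nabla u_j$ are bounded. Then
$\nabla e_j=u_j\nabla d_j+d_{j-1}\nabla u_j=O(j^{-2-\beta})$. Let
$$
(\Lambda e)_j=\nabla e_{j+1}-\nabla e_j-Q_y\,e_j-Q_d\nabla e_j,
$$
the derivatives being taken at $(y_j,d_j)$. The equation says that
$(\Lambda e)_j$ equals the quadratic Taylor remainder of $Q$, which is
$O(|d_j|j^{-3})$ by (\ref{Qbounds}). The shifted orbit $y_{j-1}=y_j-d_j$ is one
such solution, so $(\Lambda d)_j=O(|d_j|j^{-3})$. From the identity
$$
(\Lambda e)_j=u_j(\Lambda d)_j+d_{j+1}\nabla u_{j+1}-(1+Q_d)\,d_{j-1}\nabla u_j
$$
the equation takes the form
$$
\nabla u_j=\mu_j\nabla u_{j+1}+j^{-3}N_j(u_j,v_j),\qquad
\mu_j=\frac{d_{j+1}}{(1+Q_d)\,d_{j-1}}.
$$
Here $N_j(0,0)=0$, and on each bounded subset of $\Cc^2$ the $N_j$ are
holomorphic and uniformly bounded for large $j$. The products
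$\mu_j\cdots\mu_{i-1}$ are bounded uniformly in $i\geq j$, because the $d$'s
telescope and $Q_d(y_j,d_j)$ is summable. So the solutions with $u,v$ bounded
are exactly those of
\begin{equation}\label{fixed}
v_j=j\sum_{i\geq j}\mu_j\cdots\mu_{i-1}\,i^{-3}N_i(u_i,v_i),\qquad
u_j=-w-\sum_{i>j}\frac{v_i}i,
\end{equation}
for some $w\in\Cc$.

Fix $T$ and let $|w|\leq T$. Substitute the first formula of (\ref{fixed}) in
the second, and regard the result as a map on the ball
$\sup_{j\geq J}(|u_j+w|+|v_j|)\leq1$. Its values satisfy
$|u_j+w|+|v_j|=O(1/j)$, and by Cauchy's estimates its Lipschitz constant is
$O(1/J)$. For large $J$ there is a unique fixed point. It is holomorphic in $w$,
real for real $w$ and zero for $w=0$. By uniqueness, different choices of $T$
and $J$ give the same solution. This is the required family, with
$\varepsilon_j=|d_j|$ and $\lambda=1$.

Finally, let $y_j+e_j$ come from an orbit of $g$ and lie between $y_{j+1}$ and
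$y_{j-1}$. Then $e_j=O(|d_j|)$, and (\ref{Qbounds}) gives
$$
|\nabla e_{j+1}-\nabla e_j|\leq C\big(j^{-3-\beta}+j^{-1-\beta}|\nabla e_j|\big).
$$
Summing from $j$ to infinity yields $\nabla e_j=O(j^{-2-\beta})$. So $u$ and $v$
are bounded, and the orbit solves (\ref{fixed}) with some $w\in[-1,1]$. This
ends the proof of Proposition \ref{curves}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distortion Result}\label{distortion}

This section contains the proof of Theorem \ref{denjoy}. We continue the orbits
near a non-periodic orbit $z_k=g^k(z_0)$ into the complex domain as far as
possible, and show that almost everywhere the only obstruction is that some
coordinate moves by $r$.

For $w\in\Cc$ put $x_k(w)=x_k^-(w)$ when $-k$ is large, and define the following
terms by (\ref{rec}) for as long as $|x_k(w)-z_k|<r$. Each $x_k$ is holomorphic
on the open set where it is defined. We say that $w$ is {\it admissible} if
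$$
|x_k(w)-z_k|<r\quad\text{and}\quad\im w\,\im x_k(w)\geq0
\qquad\text{for all }k\in\Zz.
$$
We say that $w_*$ is {\it matched} if there is a holomorphic function $\psi$ on
a neighbourhood of $w_*$ such that $x_k=x_k^+\circ\psi$ there for all large $k$.
By (\ref{rec}), it is enough to check this for two consecutive indices which are
large in terms of a bound on $|\psi|$.

\begin{lemma}\label{open}
Let $w_*$ be admissible and matched. Suppose that either $\im w_*>0$, or $w_*$
is real and $x_k'(w_*)\geq0$ for all $k$. Then all the points near $w_*$ are
admissible.
\end{lemma}

\begin{proof}
Take a disc centred at zero containing $w_*$ and $\psi(w_*)$. On it,
$x_k^\pm-z_k$ is univalent, typically real and smaller than $r$ for large
$\pm k$. So $\im x_k(w_*)>0$ in the first case, and $x_k'(w_*)>0$ in the second,
when $-k$ is large. By Lemma \ref{sturm} the same holds for all $k$. It follows
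that $\im\psi(w_*)>0$ in the first case, and that $\psi$ is real with
$\psi'(w_*)>0$ in the second. The conditions of admissibility therefore hold on
one neighbourhood of $w_*$ for all large $|k|$. Each of the finitely many other
conditions also holds near $w_*$.
\end{proof}

The origin is matched, with $\psi_0=(x_0^+)^{-1}\circ x_0^-$, by Proposition
\ref{curves}(i). So it is an interior point of the admissible set. Let $R$ be
the connected component of that interior which contains it. The domain $R$ is
symmetric about the real axis. It is not the whole plane, because $x_0$ is
bounded and non-constant on it.

\begin{lemma}
$R$ is simply connected.
\end{lemma}

\begin{proof}
Let $\Delta$ be the inside of a Jordan curve in $R$. For large $-k$, $x_k$ is
holomorphic near $\bar\Delta$ with $|x_k-z_k|<r$. If this is true for $k-1$ and
$k$, then $x_{k+1}$ is holomorphic near $\bar\Delta$, and the maximum principle
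gives $|x_{k+1}-z_{k+1}|<r$. So it is true for all $k$. The harmonic function
$\im x_k$ vanishes at real points, hence it is non-negative on the boundary of
$\Delta\cap\{\im w>0\}$ and also inside. The lower half-plane is treated in the
same way. Thus $\Delta\subset R$.
\end{proof}

Let $W\colon\Dd\to R$ be the Riemann map with $W(0)=0$ and $W'(0)>0$. It is
typically real, and so are the functions
$$
f_k=x_k\circ W-z_k,\qquad k\in\Zz.
$$

\begin{lemma}\label{exit}
For almost every $\zeta\in\partial\Dd$ there is $k$ such that $|f_k(\zeta)|=r$.
\end{lemma}

\begin{proof}
We first extend the germ $\Psi=\psi_0\circ W$ to $\Dd$. Near zero we have
$z_k+f_k=x_k^+\circ\Psi$, so $f_k'(0)=\xi_k^+\Psi'(0)$. Given $t<1$, by
(\ref{growth}) there is $C$, independent of $k$, such that $|f_k|\leq C\xi_k^+$
on $|\zeta|<t$. For large $k$, the function $x_k^+$ is univalent on $|w|<2C$ and
its image contains the closed disc of radius $C\xi_k^+$ around $z_k$. Then
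$(x_k^+)^{-1}(z_k+f_k)$ continues $\Psi$ to $|\zeta|<t$, and is typically real.
Hence $\Psi$ is a typically real function on $\Dd$.

By Lemma \ref{typical}, at almost every $\zeta_*\in\partial\Dd$ the functions
$W$, $\Psi$ and all the $f_k$ have finite radial limits. By symmetry we may take
$\im\zeta_*>0$. The point $w_*=W(\zeta_*)$ is on the boundary of $R$. Assume
that $|f_k(\zeta_*)|<r$ for every $k$. By induction on $k$, each $x_k$ is then
holomorphic near $w_*$, with value $z_k+f_k(\zeta_*)$ at $w_*$. So $w_*$ is
admissible.

Choose $T$ larger than the supremum of $|\Psi|$ on the radius ending at
$\zeta_*$, and $l$ large in terms of $T$. For $k\geq l$ the identity
$x_k\circ W=x_k^+\circ\Psi$ continues along that radius. We can thus define
$\psi=(x_l^+)^{-1}\circ x_l$ near $w_*$. The equality
$x_{l+1}=x_{l+1}^+\circ\psi$ holds on a curve that tends to $w_*$, hence on a
neighbourhood of $w_*$. So $w_*$ is matched.

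This curve consists of admissible points of the upper half-plane. Consequently,
either $\im w_*>0$, or $w_*$ is real and
$x_k'(w_*)=\lim\im x_k(w)/\im w\geq0$ for all $k$. By Lemma \ref{open}, $w_*$
belongs to $R$, a contradiction.
\end{proof}

A small interval around $z_0$ has pairwise disjoint iterates modulo one. So
$\sum_kf_k(t)\leq1$ for small $t>0$. By (\ref{growth}), $\sum_kf_k'(0)$ is
finite and $s=\sum_kf_k$ is a typically real function on $\Dd$. Lemma \ref{exit}
and (\ref{weak}) give
$$
\frac23=m(E)\leq\sum_{k\in\Zz}\frac{2f_k'(0)}r,
\qquad\text{that is,}\qquad s'(0)\geq\frac r3.
$$

Consider now the function $\rho(x)=\sum_{k\in\Zz}Dg^k(x)$. At
$x=z_0+f_0(\zeta)$, for small real $\zeta$, it equals $s'(\zeta)/f_0'(\zeta)$.
So it is analytic near $z_0$, and by (\ref{growth})
$$
|D\log\rho(z_0)|
=\frac1{f_0'(0)}\left|\frac{s''(0)}{s'(0)}-\frac{f_0''(0)}{f_0'(0)}\right|
\leq\frac{8\rho(z_0)}{s'(0)}\leq\frac{24}r\,\rho(z_0).
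$$
This holds at every non-periodic point. If $x$ is such a point, the interval $I$
between $x$ and $g^q(x)-p$ contains no periodic points, and its iterates have
disjoint interiors modulo one. Hence $\int_I\rho\leq1$. Since
$\rho(x)=\rho(g^q(x))\,Dg^q(x)$, we conclude that
$$
|\log Dg^q(x)|\leq\int_I|D\log\rho|\leq\frac{24}r,
$$
and Theorem \ref{denjoy} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Liouville Rotation Numbers}\label{liouville}

To prove Theorem \ref{regular} we put the inequality in a form that is stable
under uniform convergence of the circles.

\begin{lemma}\label{fields}
In the conditions of Theorem \ref{denjoy}, every positive Jacobi field along any
orbit of $g$ satisfies $|\log(\xi_q/\xi_0)|\leq24/r$.
\end{lemma}

\begin{proof}
Along a non-periodic orbit, $Dg^k(x_0)$ is a positive and summable Jacobi field.
By Lemma \ref{jacobi}(iii), $\xi$ is proportional to it, and Theorem
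\ref{denjoy} applies.

Along a periodic orbit, $\eta_j=\xi_{jq}$ is a positive solution of
(\ref{trace}). If $\tau=2$ it is constant. Otherwise it is a non-negative
combination of $\lambda^j$ and $\lambda^{-j}$, so
$|\log(\xi_q/\xi_0)|\leq|\log\lambda|$. In this case the periodic point is
hyperbolic, hence isolated, and the adjacent points of the circle tend to it in
one direction of time at the rate $\lambda$. So $\lambda$ or $\lambda^{-1}$ is a
limit of averages of $Dg^q$ over intervals of non-periodic points. Thus
$|\log\lambda|\leq24/r$.
\end{proof}

For $M\in\Nn$ let $\CC_M$ be the class of pairs $(H,g)$, where $g$ is an
invariant circle of $H$, such that:
\begin{itemize}
\item $|g(0)|\leq M$, the maps $g^{\pm1}$ are $M$-Lipschitz, and $b\geq1/M$ on
the graph of $g$;
\item $H$ and $G(x,x')-x'$ are holomorphic and bounded by $M$ on
$\NN_{1/M}(g)$, and $\re\partial_1G\leq-1/M$ there.
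\end{itemize}
Every pair is in some $\CC_M$. By the theorems of Arzel\`a--Ascoli and Montel,
any sequence in $\CC_M$ has a subsequence converging to an element of $\CC_M$,
uniformly for $g$ and locally uniformly for $H$ and $G$.

We claim that there is $\delta(M,q)>0$ with the following property. If
$(H,g)\in\CC_M$ has its rotation number within $\delta(M,q)$ of a fraction
$p/q$, then all the positive Jacobi fields along orbits of $g$ satisfy
\begin{equation}\label{near}
|\log(\xi_q/\xi_0)|\leq24M+1.
\end{equation}
Otherwise, as $p$ takes finitely many values, there is a sequence of
counterexamples whose rotation numbers tend to some $p/q$. Normalise them by
$x_0\in[0,1]$ and $\xi_0=1$. The ratios $\xi_{k\pm1}/\xi_k$ are uniformly
bounded. So a subsequence converges to a circle with rotation number $p/q$ and
width $1/M$, carrying a positive Jacobi field that contradicts Lemma
\ref{fields}.

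Choose $L(q)\geq1/\delta(M,q)$ for all $M\leq q$, and let $(H,g)\in\CC_M$ have
rotation number $\alpha\in\LL$. As $|\alpha-p_n/q_n|<1/q_{n+1}$, inequality
(\ref{near}) holds for infinitely many $q=q_n$.

For almost every $x$ the sequence $Dg^k(x)$ exists and is a positive Jacobi
field. Hence $|g^{q_n}(I)|\geq e^{-24M-1}|I|$ for every interval $I$ and
infinitely many $n$. There are no wandering intervals, so $g$ is conjugate to a
rotation by Poincar\'e's classification.

The regularity follows as in Arnaud's use of the Green bundles \cite{Arnaud1}.
By (\ref{near}) and Lemma \ref{jacobi}(iii), along the orbit of any $x$ there is
just one positive Jacobi field with $\xi_0=1$. Every limit of
$(g(y)-g(y'))/(y-y')$ as $y,y'\to x$ is the term $\xi_1$ of such a field. So the
limit is unique at every $x$, which means that $g$ is $C^1$. That proves Theorem
\ref{regular}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
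\section{Entire Potentials}\label{entire}

Throughout this section $\varphi$ is entire, and $\Hh$ is the upper half-plane.

\subsection{Rational Circles}

We prove Theorem \ref{norational}. Let $g$ be an invariant circle of
(\ref{standard}) with rotation number $p/q$. Theorem \ref{denjoy} holds for
every $r$, so $Dg^q=1$ on each component of the set of non-periodic points. The
endpoints of such a component are fixed by $g^q-p$, which is then the identity
on it. This is absurd, so all the points are periodic.

Let $Z\subset\Cc^q$ be the analytic set of the solutions of (\ref{standard})
with $x_{k+q}=x_k+p$, and let $\gamma\subset Z$ be the real curve of the orbits
of $g$. Put $s=x_0+\dots+x_{q-1}$, which maps $\gamma$ bijectively onto $\Rr$.
We need three facts.

First, every real point $(x_k)$ of $Z$ is on $\gamma$. Take the least $y$ such
that $g^k(y)\geq x_k$ for all $k$. There is equality at some index, hence by
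(\ref{standard}) at the adjacent ones, and so at all of them.

Second, near each point of $\gamma$ the set $Z$ is a smooth complex curve with
local coordinate $s$. By Lemma \ref{jacobi}(ii), the equations with $0<k<q$
define a smooth curve parametrised by $x_0$. It contains an arc of $\gamma$, so
the last equation holds identically on it. Also $ds/dx_0>0$ on $\gamma$.

Third, $s$ is a proper map from $Z^+=\{x\in Z\colon\im x_k>0\text{ for all }k\}$
to $\Hh$. If $s$ is bounded, so are the $\im x_k$, being positive with sum
$\im s$. Then $\varphi(x_k)$ is bounded, by periodicity. By (\ref{standard}) the
differences $x_{k+1}-x_k$, whose sum is $p$, are bounded too, and so is $x$. A
limit point with $\im s>0$ is in $Z^+$ by Lemma \ref{sturm}.

The fibres of $s$ in $Z^+$ are compact analytic sets, hence finite. The
one-dimensional part of $Z^+$ is not empty, since it contains one side of
$\gamma$. It is therefore a finite branched covering of $\Hh$. When $s$ tends to
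a real value its preimages stay bounded, and they can only accumulate at real
points of $Z$. By the first two facts the covering has degree one.

So each $x_k$ is a holomorphic function of $s\in\Hh$ with positive imaginary
part, and it extends across the real axis with real values. By reflection it is
entire, and an entire function preserving both half-planes is affine. As
$x_k(s+q)=x_k(s)+1$, all the slopes are $1/q$. Thus $g$ is a translation, and
$\varphi(x)=g(x)+g^{-1}(x)-2x=0$. This proves the first claim.

For the second, consider the compact set of trigonometric polynomials of degree
at most $M$ with $1/M\leq\max_\Rr|\varphi|\leq M$. Their invariant circles with
$|g(0)|\leq M$ are uniformly bi-Lipschitz. So the rotation numbers of these
circles form a compact set, which contains no rational by the first claim. It is
thus at a distance $\delta'(M,q)>0$ from the fractions with denominator $q$. It
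suffices to require also $L(q)\geq1/\delta'(M,q)$ for all $M\leq q$.

\subsection{Natural Boundaries}

We prove Theorem \ref{boundary}. Since $h'>0$ on $\Rr$, we have $\im h>0$ on the
lines $\im\theta=y$ with $y>0$ small. Suppose there is a first $y<\sigma$ for
which $\im h$ vanishes at a point $\theta_0$ of the line. Lemma \ref{sturm},
applied to $x_k=h(\theta_0+k\alpha)$, shows that $\im h$ vanishes on a dense
subset of it. But its mean is $y$. Hence $\im h>0$ for $0<\im\theta<\sigma$.

For $n\neq0$, the $n$-th Fourier coefficient of $\im h$ on the line
$\im\theta=y$ is $i\hat h_n\sinh(2\pi ny)$. By positivity its modulus is at most
the mean $y$. If $\sigma=\infty$, all these $\hat h_n$ vanish and $\varphi=0$.
So $\sigma$ is finite, and the bound on $\hat h_n$ follows by letting
$y\to\sigma$. The bound on $h''/h'$ is the first inequality of (\ref{growth})
for the typically real function
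$\zeta\mapsto h(\theta+\frac{4\sigma}\pi\operatorname{artanh}\zeta)-h(\theta)$.
This proves (i).

Suppose now that $h$ extends across a segment of the line $\im\theta=\sigma$.
Some translate of the segment by $l\alpha$, $l\geq2$, overlaps it modulo one. So
there is a disc $B$, centred on the line, to which both $h(\theta)$ and
$h(\theta+l\alpha)$ extend. Let $X(x_0,x_1)$ be the term $x_l$ of the solution
of (\ref{standard}) with the given initial values. It is an entire function, and
$\partial_2X\not\equiv0$ by Lemma \ref{jacobi}(ii). Hence
$$
\Gamma=\{(\theta,x)\in B\times\Cc\colon X(h(\theta),x)=h(\theta+l\alpha)\}
$$
is an analytic curve. It contains the graph of $h(\theta+\alpha)$ over the lower
half of $B$. The points near which $\Gamma$ is not the graph of a holomorphic
function of $\theta$ project onto a countable subset of $B$.

By (i) and Fatou's theorem, $h(\theta+\alpha)$ has a finite vertical limit at
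almost every point of the line. Choose such a point $\theta_*\in B$ outside the
countable set, and let $x_*$ be the limit. Near $(\theta_*,x_*)$ the curve
$\Gamma$ is the graph of a holomorphic function, which agrees with
$h(\theta+\alpha)$ on a vertical segment. So $h$ extends to discs of a common
radius around $\theta_*$ and $\theta_*+\alpha$. By (\ref{hull}) it extends to
the discs of that radius around all the points of $\theta_*+\alpha\Zz+\Zz$.
These points are dense on the line, which contradicts the definition of
$\sigma$. This proves (ii).

Finally, let $K_j\to K$ with $\sigma(K_j)\geq\sigma_0>0$, and normalise the hull
functions by $\hat h_0=0$. By (i), their Fourier coefficients are bounded by
$\sigma_0/\sinh(2\pi|n|\sigma_0)$. So a subsequence converges on
$|\im\theta|<\sigma_0$ to a solution $h$ of (\ref{hull}) for $K\varphi$, with
$h'\geq0$ on $\Rr$. The sequence $h'(\theta+k\alpha)$ is a non-negative Jacobi
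field, so a zero of $h'$ would make it vanish on a dense set. Hence $h$ is a
hull function and $\sigma(K)\geq\sigma_0$, which is upper semicontinuity.

For diophantine $\alpha$, the invariant curve theorem in the form of \cite{LM}
states that a hull function persists under small analytic perturbations of the
generating function. The set $\{K\colon\sigma(K)>0\}$ is therefore open. At its
boundary points $\sigma$ vanishes, and by upper semicontinuity it tends to zero
there. The proof of Theorem \ref{boundary} is complete.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
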